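\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Fake projective planes]
{A direct construction of fake projective planes with an order 7 automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field of characteristic different from
$2$, $3$ and $7$ we construct six fake projective planes with an order 7
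automorphism, as cyclic covers of explicit elliptic surfaces. The
construction uses neither uniformization nor a computer. We prove that
they are the only fake projective planes with $p_g=0$ on which the
nonabelian group of order 21 acts faithfully.

We also prove that a fake projective plane with an order 7 automorphism
exists in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$. By
{\it a fake projective plane} over $k$ we mean a smooth projective surface
with $b_1=0$, $b_2=1$ and ample canonical class. Let $G$ denote the
nonabelian group of order 21.

The first complex example is due to Mumford \cite{Mum}, who used 2-adic
uniformization. Starting from an elliptic surface derived from it, Keum
\cite{K1} obtained a fake projective plane with an order 7 automorphism,
birational to a cyclic cover of a Dolgachev surface. A direct construction
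of the elliptic surface was left open there, and was sought again in
\cite{K2}, \cite{K3}.

The arithmetic classification of Prasad and Yeung \cite{PY}, completed by
computer by Cartwright and Steger \cite{CS}, lists six complex fake
projective planes with an order 7 automorphism. Each has automorphism group
$G$. Their equations were found and verified through extensive machine
computation by Borisov and Keum \cite{BK} and Borisov \cite{Bo}. The
symplectic study \cite{APY} starts from these surfaces. Joshi \cite{Jo}
obtains fake projective planes by reduction outside an unspecified finite
set of characteristics, and expects them to exist in all characteristics.

In this paper we prove the following.

\begin{enumerate}
\item {\it If $p\ne2,3,7$, there are exactly six fake projective planes
over $k$ with $p_g=0$ that admit a faithful action of $G$} (Theorem
\ref{six}). Four are birational to cyclic covers of degree 7 of elliptic
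surfaces with multiple fibres of multiplicities $(2,3)$. For the other two
the multiplicities are $(2,4)$. They are constructed explicitly from the
roots of
$$4w^2+3w+1,\qquad w^2+3w+4,\qquad \mu^2+\mu+2 .$$
\item {\it For every $p$ there is a fake projective plane over $k$ with
$K^2=9$ and an order $7$ automorphism} (Theorem \ref{all}).
\end{enumerate}

Over $\bbC$ the number six is known, and what is new is the construction.
As far as we know, it is the first construction of a fake projective plane
that needs neither uniformization nor a computer. In positive
characteristic there is no analogue of Yau's theorem, and the
classification itself appears to be new. We do not classify the surfaces
for $p=2,3,7$. Nor do we decide whether, for $p>0$, an order 7
automorphism always extends to an action of $G$.

The passage between the elliptic surface and the fake projective plane
follows Keum \cite{K1}, \cite{K2}, \cite{K3}, with proofs adapted to
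positive characteristic. The main work is to find a $(-3)$-curve on the
elliptic surface. For multiplicities $(2,3)$ we write the generic fibre as
the difference of two torsors, of orders 2 and 3. The classical product
formula for theta functions then reduces the problem to a few linear
equations. For the other multiplicities we solve a unit equation on a
rational curve. Only the case $p=7$ of (2) uses arithmetic groups. There we
combine \cite{PY} with a smoothness theorem of Richarz \cite{Ar}.

\section{Elliptic surfaces with a $(-3)$-curve}

Put $K=k(t)$. The valuation $\val$ of a completion of $K$ is extended to
its algebraic closure. For $p\neq3$, $\zeta$ is a primitive cube root of 1.
For $\delta\in k^*$ let $J$ be the elliptic curve
$$x+y+z=t,\qquad xyz=\delta$$
over $K$. Rescaling $x,y,z,t$ changes $\delta$ arbitrarily. The minimal
model of $J$ is a rational surface with a fibre of type $I_9$ over
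$t=\infty$. Its other singular fibres lie over $t^3=27\delta$. They are
irreducible, and nodal if $p\ne3$. The group $J(K)=\{O,\pm T\}$ consists of
the three points at infinity. We choose $O$ so that $-(x,y,z)=(x,z,y)$.
Translation by $T$ permutes $x,y,z$ cyclically.

Over $\overline K_\infty$ the curve $J$ is a Tate curve
$\overline K_\infty^*/q^{\bbZ}$ with $\val q=9$. We call
$\val u\in\bbQ/9\bbZ$ the {\it position} of the point $u$. We may assume
that $T$ has position 3. Define $\varphi$ on $\bbQ/9\bbZ$ by
$$\varphi(d)=\max(2-|d|,-1)\quad\text{for } |d|\le 9/2 .$$
The minimal model of $J$ is obtained from the toric compactification of
$xyz=\delta$ with rays $(\varphi(d),\varphi(d-3),\varphi(d+3))$,
$d\in\bbZ/9\bbZ$, by blowing up three points. The exceptional curves are
$O,\pm T$. Hence, if a point does not meet these three sections, its
coordinates are units over finite values of $t$, and over $\infty$
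\begin{equation}\label{val}
\val(x,y,z)=(\varphi(d),\varphi(d-3),\varphi(d+3)),
\end{equation}
where $d$ is its position.

Let $C$ be a $J$-torsor of order prime to $p$, and $X\to\bbP^1$ its
relatively minimal model, with fibre class $F$. We use the following
standard facts (\cite{CD} Ch.~V, \cite{LLR}). The torsor is determined by
its local classes, since a rational surface has trivial Brauer group. Where
the local class has order $m$, the fibre of $X$ is $m$ times a fibre of the
same type as that of $J$. If $m>1$, this type is $I_b$, $b\ge0$, and the
normalized local base change of degree $m$ is \'etale over $X$ and has a
section. The Galois group acts on its special fibre by a translation of
order $m$, or by a rotation of order $m$ of the cycle. Finally
$p_g(X)=q(X)=0$, $b_2(X)=10$, and $K_X\sim -F+\sum(m_i-1)\Phi_i$, where the
$m_i\Phi_i$ are the multiple fibres.

Suppose that there are exactly two multiple fibres, of multiplicities
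$(2,3)$, $(2,4)$ or $(3,3)$. Then $F$ is numerically equivalent to $nK_X$,
with $n=6,4,3$ respectively. Let $\tau$ be translation by $T$ or $-T$, and
let $m(\Theta_1+\dots+\Theta_9)$ be the fibre over $\infty$, numbered
cyclically. Suppose that $\tau\Theta_i=\Theta_{i+3}$, and that $E$ is a
smooth rational curve with $E^2=-3$ and
$$E\cdot(\Theta_1,\dots,\Theta_9)=(0,1,\alpha,0,0,\beta,0,0,\gamma).$$
Then $E\cdot K_X=1$ and $1+\alpha+\beta+\gamma=n/m$. We call $(X,E)$ an
{\it admissible pair} if $m=1$ and $E\cap\tau E=\emptyset$. In that case
$\Theta_1,\Theta_2,E$ and their translates form three disjoint chains
$$(-2)\,\textrm{---}\,(-2)\,\textrm{---}\,(-3).$$

\begin{lemma}\label{pattern}
For any $m$, the curves $E$ and $\tau E$ are disjoint exactly in the
following cases:
$$\begin{array}{c|c|c|c|c}
n/m&2&3&4&6\\ \hline
(\alpha,\beta,\gamma)&(1,0,0)&(1,0,1)&(1,2,0)&(2,1,2)\ \ ({\rm Case\ I})\\
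&&(0,2,0)&(0,1,2)&(1,3,1)\ \ ({\rm Case\ II})
\end{array}$$
\end{lemma}

\begin{proof}
The class $\tau E-E$ is orthogonal to $F$, so it equals $\sum a_i\Theta_i$
with $a_i\in\bbQ$. Intersecting with the $\Theta_i$ shows that the numbers
$a_i-a_{i+1}$ are
$\gamma,\gamma+1,\alpha+1,\alpha+1,\alpha,\beta,\beta,\beta,\gamma$,
diminished by their mean. The sum of their squares is
$-(\tau E-E)^2=6+2E\cdot\tau E$. Hence
$$2E\cdot\tau E=3(\alpha^2+\beta^2+\gamma^2)+4\alpha+2\gamma-(n/m)^2-3,$$
and the table lists the zeros of the right side.
\end{proof}

\section{Four Dolgachev surfaces}

In this section $p\ne2,3,7$.

\begin{proposition}\label{23}
Up to isomorphism there are exactly four admissible pairs with
multiplicities $(2,3)$, two in Case {\rm I} and two in Case {\rm II}.
\end{proposition}

\subsection*{Two torsors}
Let $\kappa\ne0,1$, and put $\delta=\kappa^2$, $t_2=4-\kappa$,
$\sigma^2=t_2-t$ and $g(v)=v^2-\sigma v+1$. The curve
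\begin{equation}\label{C2}
g(v)g(v')=\kappa(1-vv')
\end{equation}
in $\bbP^1\times\bbP^1$ descends, by
$(\sigma,v,v')\mapsto(-\sigma,-v,-v')$, to a curve $C_2$ over $K$. The
function $\eta=1-\sigma v$ defines a line bundle $L_2$ of degree 2 on
$C_2$, with space of sections $V_2=K+K\eta$.

\begin{lemma}\label{two}
{\rm (a)} For finite $\sigma$ the curve \eqref{C2} is smooth unless
$t=3e^2$ with $e^3=\kappa$. In that case it is irreducible with one node,
at $\eta=e^2+e-1$, if $\sigma\ne0$. If $\sigma=0$, then $e=-2$ and it
consists of two $(1,1)$-curves meeting transversally.

{\rm (b)} The curve $C_2$ is a $J$-torsor of order $2$, nontrivial exactly
at $t_2$. After rescaling, every torsor of order $2$ that is nontrivial
only at one finite place arises from a unique $\kappa$.
\end{lemma}

\begin{proof}
The curve \eqref{C2} parametrizes the ordered triples $(v_1,v_2,v_3)$ of
roots of the cubics $(v-c)g(v)-\kappa v$, $c\in\bbP^1$. This pencil has no
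base points. So the curve is smooth except for a node at each triple root
$v_0$. Comparing coefficients, the triple roots are given by
$\sigma=3v_0-v_0^3$ and $e^3=\kappa$, where $e=1-v_0^2$. Then $t=3e^2$,
$\sigma=(2+e)v_0$ and $1-\sigma v_0=e^2+e-1$. If $\sigma=0$, then $e=-2$ and
the equation is $(vv'-3)^2+(v-v')^2=0$. This proves (a).

Write $\sigma=\rho+\rho^{-1}$. Let $x=(v_1-\rho)(v_2-\rho^{-1})$, and let
$y,z$ be its cyclic permutations. These functions have simple poles, at
three points in all, and satisfy $x+y+z=t$, $xyz=\kappa^2$. They identify
$C_2$ with $J$ over $\overline K$, with origin $(\rho,\rho^{-1},\infty)$.
Thus the Jacobian of $C_2$ is a quadratic twist of $J$. The twist is
trivial, because translation by $T$ is defined over $K$.

There are local points at finite $t\ne t_2$ by (a), and the origin is a
$K_\infty$-point since $\rho^2\in K_\infty$. At $\sigma=0$ the Galois
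involution has no fixed point, as $\kappa\ne1$, so the local class has
order 2. If this fibre is smooth, the involution is translation by
$(x,y,z)=(4,-\kappa/2,-\kappa/2)$. The points of order 2 on smooth fibres
of $J$ are the points $(x,y,y)$ with
\begin{equation}\label{disc}
t^3-27\delta=(x-y)^2(x+8y)\ne0 .
\end{equation}
Up to scale they correspond bijectively to the values $\kappa\ne0,1,-8$.
At a nodal fibre there is only one class of order 2, and it is given by
$\kappa=-8$.
\end{proof}

Next let $t-t_3=h\lambda^3$, with $t_3\in k$ and $h\in k^*$. Let
$f=h\lambda^3+\cdots$ be a cubic polynomial in $\lambda$ whose norm from
$K(\lambda)$ to $K$ is $t^3-27\delta$. Put $V_3^*=K(\lambda)$, and let
$C_3$ be the plane cubic
\begin{equation}\label{C3}
\Tr(f\xi^3)=3t\Nm(\xi),\qquad \xi\in V_3^*,
\end{equation}
with $L_3=\calO(1)$. In terms of conjugates its equation is
$\sum f_i\xi_i^3=3t\xi_0\xi_1\xi_2$.

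Over $K_\infty$ write $f^{1/3}\xi=\psi_0+\psi_1+\psi_2$ with
$\psi_i\in\lambda^iK_\infty$. The equation becomes
\begin{equation}\label{hesse}
(1-\vartheta)(\psi_0^3+\psi_1^3+\psi_2^3)+(6+3\vartheta)\psi_0\psi_1\psi_2=0,
\end{equation}
where $\vartheta=t/\Nm(f^{1/3})=1+O(t^{-3})$.

\begin{lemma}\label{three}
The curve $C_3$ is a $J$-torsor of order $3$, nontrivial exactly at $t_3$.
Conversely, suppose that a torsor of order $3$ is nontrivial only at a
finite place $t_3$ and does not come from $H^1(K,\langle T\rangle)$. Then,
together with any line bundle of degree $3$, it is of the form $(C_3,L_3)$.
\end{lemma}

\begin{proof}
A diagonal substitution over $\overline K$ turns \eqref{C3} into
$U^3+V^3+(t^3-27\delta)W^3=3tUVW$. The three functions
$(tW+\zeta^iU+\zeta^{-i}V)/3W$ identify this curve with $J$.
Multiplication by $\lambda$ is translation by $\pm T$, so the Jacobian is
$J$. Hensel's lemma gives local points at finite $t\ne t_3$, and by
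\eqref{hesse} also at $\infty$. A local solution at $t_3$ could be made a
unit by multiplying it by a power of $\lambda$. This would give
$f(0)=t_3$, whereas $f(0)^3=t_3^3-27\delta$.

For the converse, translation by $T$ lifts to a linear map $A$ of the space
of sections, with $A^3\in K^*$. At a finite place other than $t_3$ the
fibre is integral, so a multiple of $A$ is an automorphism of the lattice
of integral sections. Hence $3$ divides $\val A^3$ there. If $A^3$ were a
cube, the cubic would be $\sum a_i\xi_i^3=3b\xi_0\xi_1\xi_2$ over $K$. Its
quotient by $T$, namely $x+y+z=3b$, $xyz=a_0a_1a_2$, would have a
$K$-point, contrary to the hypothesis. So $K[A]=K(\lambda)$, and the
equation is $\Tr(f\xi^3)=3b\Nm(\xi)$ with $f\in K(\lambda)$, $b\in K$.

The ratio $t^3/\delta$ is an invariant of $(J,\langle T\rangle)$ over
$\overline K$. By the first paragraph we can therefore scale the equation
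so that $b=t$ and $\Nm f=t^3-27\delta$. We may still replace $f$ by
$f\xi^3/\Nm\xi$. Over a finite $t\ne t_3$ this changes the three orders of
$f$ by any combination of the permutations of $(2,-1,-1)$. Thus the orders
can be made a permutation of $(0,0,0)$, $(1,0,0)$ or $(1,-1,0)$. In the
last case the terms $f_i\xi_i^3$ have distinct valuations, and there is no
local point. So $f$ is a cubic polynomial, with leading coefficient
$\zeta^ih$. If $\zeta^i\ne1$, then $1-\vartheta$ is a unit, and
\eqref{hesse} has no solution for the same reason.
\end{proof}

Assume $t_2\ne t_3$. Let $C$ be the torsor of $J$-equivariant isomorphisms
$C_2\to C_3$. Its model $X$ has multiplicities $(2,3)$. Let
$\Delta\colon C_2\times C_3\to C$ be the difference map, and put
$$L_6=R^1\Delta_*(L_2\boxtimes L_3^{-1}).$$
The degree on the fibres of $\Delta$ is $-1$, so $L_6$ is a line bundle. By
the K\"unneth formula it has degree 6, and
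\begin{equation}\label{kun}
H^0(C,L_6)=V_2\otimes V_3^*=\{(P+\eta Q)/f : P,Q\in K(\lambda)\}.
\end{equation}
The signs of the two $J$-actions do not matter, as $(C_2,L_2)$ has an
involution reversing the action.

\subsection*{Theta functions}
At a place where $J$ is a Tate curve with parameter $q$, a line bundle $L$
of degree $d$ on a torsor has, over the algebraic closure and in a suitable
Tate coordinate $u$, the basis of sections
$$\theta_{d,r}(u)=\sum_{i\equiv r\ (d)}q^{i^2/2d}u^i,\qquad r\in\bbZ/d\bbZ .$$
The identity $i^2/4+j^2/2=(i+j)^2/6+(i-2j)^2/12$ gives the product formula
$$\theta_{2,i}(uu')\,\theta_{1,0}(uu'^{-2})
=\sum_{r\in\bbZ/6\bbZ,\ r\equiv i\ (2)}\theta_{6,r}(u')\,\theta_{3,r}(u).$$
By Serre duality, evaluation of \eqref{kun} at an isomorphism
$C_2\to C_3$ is the map $V_2\to V_3$ given by the section of
$L_3\otimes L_2^{-1}$. So the formula says that
\begin{equation}\label{tensor}
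\theta_{6,r}=\theta_{2,r}\otimes\theta_{3,r}^* .
\end{equation}
We say that a lattice of sections has {\it weights} $(\varepsilon_r)$ if,
after extension of scalars, it has a basis $c_r\theta_{d,r}$ with
$\val c_r=\varepsilon_r$. Weights matter only up to a common constant.

\begin{lemma}\label{convex}
Let $d\ge2$, and work over a local field over which the torsor has a point.
A lattice is the module of sections of an extension of $L$ to the minimal
regular model, nef on the special fibre, if and only if it has weights for
which the sequence $i^2\val(q)/2d+\varepsilon_i$ is convex. Then $d$
consecutive slopes of this sequence are, up to sign and a common shift, the
positions of the components, each counted with the degree on it.
\end{lemma}

\begin{proof}
In a rational Tate coordinate, sections are Laurent series $\sum a_iu^i$
over the field. The order along the component of position $j$ is
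$\min_i(\val a_i+ij)$, and the slopes of the Newton polygon are the
negatives of the positions of the zeros. Let $s$ be a general section of a
nef extension, which is globally generated, or a general element of a
lattice with convex weights. In both cases the slopes of $s$ lie in the
value group, so the closure of its zero divisor avoids the nodes. The
sections of the line bundle defined by this closure are the series whose
Newton polygon lies on or above that of $s$. Both assertions follow.
\end{proof}

The three roots of $f$ lie over the three roots of $t^3=27\kappa^2$. Thus
$$k[\lambda]/(f)=k[e]/(e^3-\kappa),\qquad t=3e^2 .$$

\begin{lemma}\label{finite}
The elements $(P+\eta Q)/f$ with
\begin{equation}\label{cong}
P,Q\in k[\lambda],\qquad P+(e^2+e-1)Q\equiv0\pmod f
\end{equation}
are the sections of an extension of $L_6$ to the part of $X$ where
$t\ne\infty$.
\end{lemma}

\begin{proof}
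We work at one finite place, and adjoin $\sigma$ and $\lambda$ to the
complete local ring. The normalized base change is \'etale over $X$. So it
suffices to find a Galois invariant lattice $\Lambda$ that comes from a nef
line bundle upstairs, and whose invariants are given by \eqref{cong}.

The models \eqref{C2} and $\sum f_i\xi_i^3=3t\xi_0\xi_1\xi_2$ give lattices
$\Lambda_2=\langle1,v\rangle$ and $\Lambda_3^*$. If the fibres are smooth,
we take $\Lambda=\Lambda_2\otimes\Lambda_3^*$, since the definition of
$L_6$ and \eqref{kun} hold over the local ring.

Otherwise $\val q=1$ and both models are semistable. The cubic is a
triangle if $\lambda=0$. If $\lambda\ne0$ it is irreducible, and its node
is the coordinate point for which $f_i=0$. Let $W_2$ be the line of
sections vanishing at the node of \eqref{C2}, and $W_3$ the line
representing the node of the cubic. When the curve concerned is reducible,
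take the whole space instead. Let $\Lambda$ be obtained from
$\Lambda_2\otimes\Lambda_3^*$ by allowing a simple pole with residue in
$W_2\otimes W_3$. Its invariants are given by \eqref{cong}, by Lemma
\ref{two}(a). (For $\sigma=0$ note that $v/\sigma=(1-\eta)/\sigma^2$ and
$e^2+e-1=1$.)

Lemma \ref{convex} and \eqref{tensor} give the following weights,
multiplied by 12. The indices are chosen so that the lines $W_2$, $W_3$
correspond to $\theta_{2,0}$, $\theta_{3,0}^*$.
$$\begin{array}{c|c|c|c}
&\Lambda_2&\Lambda_3^*&\Lambda\\ \hline
\sigma\lambda\ne0&(3,0)&(0,-4,-4)&(-9,-4,-1,0,-1,-4)\\
\sigma=0&(0,0)&(0,-4,-4)&(-6,-4,-4,-6,-4,-4)\\
\lambda=0&(3,0)&(0,0,0)&(-1,0,-1,0,-1,0)
\end{array}$$
In each row the sequence $i^2+12\varepsilon_i$ for $\Lambda$ is convex.
\end{proof}

Now consider $t=\infty$. The discriminant of \eqref{C2} with respect to
$v'$ shows that the branch values of $\eta$ are the roots of
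$$\bigl(\eta^2+(2-t)\eta+1+\kappa\bigr)^2
=4\kappa^2\eta+4\bigl((1-\eta)^2+\sigma^2\eta\bigr)^2/\sigma^2 .$$
Two of them are $(1+\kappa)t^{-1}\pm2\kappa^{3/2}t^{-3/2}+\cdots$, and two
are $t+O(1)$. The branch values of $\theta_{2,1}/\theta_{2,0}$ are
$\pm c^{\pm1}$ with $\val c=9/4$. Comparing the two configurations, this
ratio or its inverse is a unit times
$$t^{-3/4}\,\frac{\eta-\eta_-}{1-\eta/\eta_+},\qquad
\eta_-=O(t^{-1}),\quad \eta_+=t+O(1).$$
Here $\eta_\pm\in K_\infty$, because the lines spanned by the theta
functions are rational. Note that
$$(1-\eta_-/\eta_+)(P+\eta Q)
=(P+\eta_-Q)(1-\eta/\eta_+)+(P+\eta_+Q)(\eta-\eta_-)/\eta_+ .$$
The theta coordinates of $C_3$ put it in Hesse form, degenerating to the
coordinate triangle. By \eqref{hesse} they are the $\psi_i$, up to order,
roots of unity and a common factor. Put
$$S_\pm=(P+\eta_\pm Q)f^{-2/3}\in k((\lambda^{-1})),$$
and split each series into three parts according to the exponent modulo 3.
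By \eqref{tensor}, the valuations of the six theta coordinates of
$(P+\eta Q)/f$ are, up to a common constant, those of the parts of $S_-$,
and those of the parts of $S_+$ increased by $1/4$. After a substitution
$r\mapsto\pm r+\mathrm{const}$, even $r$ belong to $S_-$, and $r$ is the
exponent modulo 3.

Define a lattice at $\infty$ by
\begin{equation}\label{inf}
\begin{array}{lll}
S_-\in k\lambda+O(\lambda^{-2}),&S_+\in k\lambda^2+O(\lambda^{-1})&({\rm Case\ I}),\\
S_-\in k+k\lambda^{-1}+O(\lambda^{-3}),&S_+\in k\lambda+k+O(\lambda^{-2})&({\rm Case\ II}).
\end{array}
\end{equation}
Its weights, multiplied by 12, are $(12,11,16,15,-4,-5)$ and
$(0,-1,4,3,20,19)$. The slopes in Lemma \ref{convex}, diminished by $2/3$,
are $0,2,3,3,6,9$ and $0,2,3,6,6,6$. Hence \eqref{cong} and \eqref{inf}
define a line bundle $\calL$ on $X$ whose degrees on the $\Theta_i$ are
those of Case I or II.

In Case I, \eqref{inf} amounts to $P=O(\lambda^3)$, $Q=O(\lambda)$ and four
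linear conditions. In Case II it amounts to $P=O(\lambda^2)$, $Q=O(1)$ and
two linear conditions. The congruence in \eqref{cong} is three conditions.
As $\calL$ has no higher direct image on $\bbP^1$, we get
$\chi(\calL)=-1$ in both cases. Since $\calL\cdot K_X=1$, this means
$\calL^2=-3$.

\begin{lemma}\label{section}
The divisor $E$ of a nonzero section of $\calL$ gives an admissible pair
$(X,E)$. Every admissible pair with multiplicities $(2,3)$ is isomorphic to
one of these.
\end{lemma}

\begin{proof}
Write the divisor as $E+D$, with $E$ horizontal and $D$ vertical. Every
curve has fibre degree divisible by 6, so $E$ is integral. By adjunction
$$-3\le E^2=-3-2\calL\cdot D+D^2 .$$
Since $\calL\cdot D\ge0\ge D^2$, both vanish. Hence $D=0$ and $E$ is a
smooth rational curve. Now apply Lemma \ref{pattern}.

Conversely, let $(X,E)$ be admissible, and split its torsor into parts of
orders 2 and 3. The second does not come from $H^1(K,\langle T\rangle)$.
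Otherwise $\tau$ would fix the triple fibre pointwise and $E$ would meet
$\tau E$ (cf.\ \cite{APY} \S3.2). It has a line bundle of degree 3 by
Tsen's theorem. So Lemmas \ref{two} and \ref{three} apply.

Translating $L_3$ by a point translates $L_6$ by the same point. Hence
changing the class of $L_3$ by $T$ changes that of $L_6$ by $2T$, and we
may assume $L_6=\calO(E)|_C$. Take $\calL$ in the same Case as $E$. The
positions of $E$ are obtained from those of $\calL$ by a map
$i\mapsto\pm i+j$, $j\in\bbZ$. Both have the same sum, namely $5$ modulo 9.
This forces the sign $+$ and $3\mid j$. After replacing $E$ by a translate,
$\calO(E)\otimes\calL^{-1}$ is a combination of reduced fibres, hence a
multiple of $K_X$. It is trivial because $E^2=\calL^2$.
\end{proof}

\subsection*{Proof of Proposition \ref{23}}
The polynomial $f$ is determined by the class $\bar\lambda=c+ae+be^2$ of
$\lambda$ in $k[e]/(e^3-\kappa)$, which is subject only to
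$h\bar\lambda^3=3e^2-t_3$. This requires
$$c^2a+\kappa a^2b+\kappa cb^2=0,\qquad ca^2+c^2b+\kappa ab^2=1/h,$$
and so $abc\ne0$. Rescale $\lambda$ so that $c=1$, and put $w=\kappa ab$,
$N=w^2+w+1$. Then $w(w+1)N\ne0$, and all data are determined by $(a,w)$:
$$\kappa=\frac{-w^2}{a^3(w+1)},\qquad \frac1h=-\frac{a^2N}{w},\qquad
\frac{t_3}h=\frac{w^3-3w^2-6w-1}{w+1}.$$
Use the basis $1$, $e_1=ae$, $e_2=be^2$, in which
$$\bar\lambda=1+e_1+e_2,\quad e_1e_2=w,\quad e_1^2=-\frac{w}{w+1}e_2,\quad
e_2^2=-(w+1)e_1 .$$
We have $f/h=\lambda^3-3\lambda^2+3(1-w)\lambda+\mathrm{const}$, so
\begin{align*}
(f/h\lambda^3)^{2/3}&=1-2\lambda^{-1}+(1-2w)\lambda^{-2}+\cdots,\\
(f/h\lambda^3)^{-2/3}&=1+2\lambda^{-1}+(2w+3)\lambda^{-2}+\cdots .
\end{align*}
Replace $P$ by $hP$. In \eqref{inf} we may then replace $\eta_-$ by $0$ and
$\eta_+$ by $\lambda^3$, and \eqref{cong} becomes
\begin{equation}\label{cong2}
P(\bar\lambda)+N\Bigl(\frac{a^2}w-\frac aw e_1+\frac{e_2}{w+1}\Bigr)Q(\bar\lambda)=0 .
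\end{equation}

\medskip\noindent{\bf Case I.}
Write $P=\sum P_i\lambda^i$ and $Q=Q_1\lambda+Q_0$. Condition \eqref{inf}
says that
\begin{gather*}
P=P_3\bigl(\lambda^3-2\lambda^2+(1-2w)\lambda\bigr)+P_0,\\
Q_0+P_3=-2Q_1,\qquad -2P_3=(1-2w)Q_1 .
\end{gather*}
If $Q_1=0$, the section vanishes by \eqref{cong2}. So take $Q_1=2$,
$P_3=2w-1$, $Q_0=-2w-3$. The constant term of \eqref{cong2} determines
$P_0$. The coefficients of $e_1,e_2$ in
$\bar\lambda^3-2\bar\lambda^2+(1-2w)\bar\lambda$ are $-1$ and $w^2/(w+1)$.
So the remaining equations are
\begin{align*}
N\bigl(2a^2+(2w+1)a-2w\bigr)&=w(2w-1),\\
N\bigl(2(w+1)a^2+2wa-w(2w+1)\bigr)&=-w^3(2w-1).
\end{align*}
Subtracting the second from $w+1$ times the first gives $Ma=2w^2$, where
$M=2w^2+w+1$. The first then becomes
$$0=N(8w^3-2M)-(2w-1)M^2=-(w+1)(4w^2+3w+1).$$

\medskip\noindent{\bf Case II.}
A nonzero section has $Q\ne0$, so take $Q=1$. Condition \eqref{inf} says that
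$$P_0+2P_1+(2w+3)P_2=0,\qquad P_1+2P_2=-(2w+3),$$
and \eqref{cong2} says that
\begin{gather*}
P_0+P_1+(2w+1)P_2=-Na^2/w,\\
P_1+(1-w)P_2=Na/w,\qquad (w+1)P_1+(w+2)P_2=-N .
\end{gather*}
The second and fifth equations give $P_2=-(w^2+4w+2)/w$. The fourth then
gives $a=w+2$. The first and third are compatible if and only if
$$0=N(w+2)^2+w(2w+3)=(w+1)^2(w^2+3w+4).$$

\medskip
Thus $\calL$ has a nonzero section exactly for the following values.
$$\begin{array}{c|c|c|c|c}
&w&a&\kappa&(t_3-t_2)/h\\ \hline
{\rm I}&4w^2+3w+1=0&-(4w+1)/2&-3w-1&w+1/2\\
{\rm II}&w^2+3w+4=0&w+2&w/2&-17w-23
\end{array}$$
As elements of $\bbQ(\sqrt{-7})$, the numbers $w$, $w+1$, $a$,
$(t_3-t_2)/h$ have norm a power of 2, and $N$, $\kappa-1$ have norm 7 times
a power of 2. So none of them vanishes in $k$, and all four solutions are
allowed. The two solutions in each Case have different $\kappa$, which is
an invariant of $X$ by Lemma \ref{two}. Now the proposition follows from
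Lemma \ref{section}. \qed

\section{Multiplicities $(2,4)$ and $(3,3)$}

Let $X$ and $E$ be as in Lemma \ref{pattern}, with $E\cap\tau E=\emptyset$,
$n\le4$ and $p\ne2,3$. Because of the multiple fibres, $E\to\bbP^1$ is
given in suitable coordinates by $u\mapsto u^3$ or $u\mapsto(u^2-c_0)^2$.
Its Galois closure $B$ is a rational curve. The group is dihedral of order
8 if $n=4$ and $c_0\ne0$, and cyclic otherwise. Let $U_0,\dots,U_{n-1}$ be
the points of the generic fibre of $E$ over $k(B)$. If $n=4$ we number them
so that the {\it opposite} points $U_i$, $U_{i+2}$ correspond to $\pm u$.

The translates of $E$ are smooth and disjoint. So two of the sections
$U_i+jT$ can meet only if they are exchanged by an inertia group of the
normalized base change over $X$. This happens only for opposite points.
Hence $P=U_1-U_0$ does not meet $O,\pm T$, and \eqref{val} gives the
divisors of its coordinates. Let $d_i$ be the position of $U_{i+1}-U_i$ at
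a point of $B$ over $\infty$. Principal divisors have degree zero, so
\begin{equation}\label{bal}
\sum\varphi(d_i)=0,\quad\text{and in the cyclic case also}\quad
\sum\varphi(d_i-3)=0 .
\end{equation}

\begin{lemma}\label{double}
If $n=4$, then $m\ne2$.
\end{lemma}

\begin{proof}
If $m=2$, then $\Theta_i$ has position $i/2$ modulo $9/2$, and $E$ meets
$\Theta_2$ and $\Theta_3$ once each. So we may assume $d_0=d_2=9/2$ and
$|d_1|=|d_3|\in\{1/2,4,9/2\}$. The last value occurs if $E$ passes through
the node. Then $\sum\varphi(d_i)$ is $1$ or $-4$.
\end{proof}

\begin{proposition}\label{24}
If $p\ne2,7$, there are two nonisomorphic admissible pairs with
multiplicities $(2,4)$. If also $p\ne3$, there are no others.
\end{proposition}

\begin{proof}
We begin with the second assertion. If $(\alpha,\beta,\gamma)=(1,2,0)$, the
positions of the $U_i$ are $2,3,6,6$, or else $5/2,5/2,6,6$ with equal
values opposite. Then $\sum\varphi(d_i)$ is $1$ or $-4$. So the positions
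are $2,6,9,9$. The two points of position 9 are not opposite, for then the
sum would be $-2$. Thus $(d_i)=(0,2,4,3)$ at a suitable point $b\in B$.
Since $\sum\varphi(d_i-3)=3$, the group is dihedral. Opposite points have
different positions, so $B$ is unramified over $\infty$.

Write $B$ as a conic $r^2+s^2=1+\mu^2$ with $b=(1,\mu)$, in such a way that
$\rho(r,s)=(s,-r)$ and $\iota(r,s)=(r,-s)$ satisfy $U_i\circ\rho=U_{i+1}$
and $U_0\circ\iota=U_1$. Then $P$ has position $d_i$ at $\rho^ib$, and
$P\circ\iota=-P$. By \eqref{val} its coordinates are, after rescaling,
\begin{equation}\label{P}
x=\frac{c\,(r-1)^2}{(r+1)(r+\mu)},\qquad
y=\frac{(r+\mu s)\bigl((1+\mu)r+(\mu-1)s+1+\mu^2\bigr)}{(r-1)(r-\mu s)}
\end{equation}
and $z=y\circ\iota$, for some $c\in k^*$. The two points with $s=0$ lie
over the double fibre. At both, $P$ is the point of order 2 defining the
local class, or the node if that fibre of $J$ is singular. So
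$((1+\mu)r+1+\mu^2)/(r-1)$ takes the same value twice, which means
$$\mu^2+\mu+2=0 .$$
At most one value of $c$ makes $x+y+z$ Galois invariant, because $x$ is not
invariant. As $P$ determines $(X,E)$, there are at most two pairs.

Conversely, let $\mu^2+\mu+2=0$ and define $P$ by \eqref{P} with $c=\mu-2$.
Expanding gives
$$\delta=xyz=-4\mu^2,\qquad t=x+y+z=-\mu-16+\frac{16\mu^2}{\mu^2-r^2s^2}.$$
So $t$ is the quotient map of $B$ by $\langle\rho,\iota\rangle$. It is
ramified at $rs=0$, over $t_2=-\mu$; at $rs=\infty$, over $t_4=-\mu-16$;
and at $r^2=s^2$. Modulo 3 the three branch values are $-\mu$, $-\mu-1$,
$-\mu+1$, all nonzero. Hence $J$ is smooth over them if $p=3$ or $p=0$.

We claim that $S=\sum_{i=0}^3P\circ\rho^i$ is zero. By specialization we
may assume $p=0$. We use the height formula \cite{Sh} on the pull-back of
$J$, which has $\chi(\calO)=8$ and eight reducible fibres, of type $I_9$.
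The section $P$ meets $P\circ\rho$ at the two points at infinity of $B$. It
meets $P\circ\rho^2$ at these and at the two points $s=0$. Hence
\begin{gather*}
\langle P,P\rangle=16-\tfrac{104}9=\tfrac{40}9,\qquad
\langle P,P\circ\rho\rangle\le8-\tfrac{50}9-2=\tfrac49,\\
\langle P,P\circ\rho^2\rangle\le8-\tfrac{48}9-4=-\tfrac{12}9 ,
\end{gather*}
and $\langle S,S\rangle\le16$. But $S$ has position 0 at all eight fibres
and meets $O$ at $s=0$. If it were nonzero, its height would be at least
18. This proves the claim.

Consequently $U\mapsto U\circ\rho+P$ and $U\mapsto U\circ\iota+P$ satisfy
the dihedral relations, and define a torsor. Let $X$ be its model. The
orbit $U_0=O$, $U_1=P$, $U_2$, $U_3$ defines a rational curve $E\subset X$.
The inertia groups at $r^2=s^2$ fix some $U_i$, so the torsor is locally
trivial away from $t_2$ and $t_4$. At these two places the order of the
local class is the order of $P$ in the fibre if the fibre is smooth, and in
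the group of components otherwise.

At $s=0$ we have $P=(-3\mu-2,\mu+1,\mu+1)$. Here $x+8y=5\mu+6$ has norm 56
and is nonzero. By \eqref{disc}, either the fibre is smooth or $P$ passes
through its node. In both cases the order is 2. Over $t_4$ we have
$x=\mu-2$ and
$$(y-z)^2=4(1-\mu)(2\mu+5)^2,\qquad t_4^3-27\delta=\mu^3(2\mu+1)(2\mu+5)^4 .$$
If $2\mu+5\ne0$, the fibre is smooth and $4P=0\ne2P$. If $2\mu+5=0$, then
$P$ passes through the node. Since $x=(\mu-2)(1-(\mu+3)/r+\cdots)$ has
nonzero derivative there, $P$ meets an end of the exceptional $A_3$ chain.
In both cases the order is 4.

It remains to show that $E$ is smooth. Adjacent sections $U_i$ are disjoint
by construction. The difference $R=U_2-U_0=P(r,s)-P(s,r)$ does not meet $O$
over $\infty$ or $t_4$. Elsewhere its intersection divisor with $O$ is
bounded by the zero divisor of
$$x(r)-x(s)=\frac{-4(r-s)(r+s-1)(r+s+\mu+1)}{(r+1)(r+\mu)(s+1)(s+\mu)} .$$
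The factor $r+s+\mu+1$ vanishes only over $\infty$. As $R\circ\rho^2=-R$,
the intersection divisor is invariant under $(r,s)\mapsto(-r,-s)$, and so
it is bounded by the zero divisor of $r-s$. Thus two sections meet only
where inertia exchanges them, and then transversally. Hence $E$ is smooth.
(If these two sections pass through a node of the fibre of $X$, then $E$
meets the fibre there with multiplicity 2, and is again smooth.)

The positions of $E$ are $9,9,2,6$, so $(X,E)$ is admissible by Lemma
\ref{pattern}. The invariant $t_2^3/\delta=\mu/4$ distinguishes the two
roots.
\end{proof}

\begin{proposition}\label{33}
Let $p\ne3$. An admissible pair with multiplicities $(3,3)$ exists if and
only if $p=2$.
\end{proposition}

\begin{proof}
Suppose that there is one with $p\neq2$. Choose a coordinate $s$ on $B=E$
such that the group is generated by $s\mapsto\zeta s$ and $t=\infty$ at
$s^3=1$. The positions of the $U_i$ are $2,3,9$ or $2,6,6$. After adding a
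multiple of $T$ to $P$, and choosing $s$ and $\zeta$ suitably, the
positions of $P$ at $1,\zeta,\zeta^2$ are $0,4,5$. By \eqref{val}
$$x=c_1\frac{(s-1)^3}{s^3-1},\qquad y=c_2\frac{s-\zeta}{s-1},\qquad
z=c_3\frac{s-\zeta^2}{s-1}.$$
The invariant function $(s^3-1)t$ has equal values at $\zeta$ and
$\zeta^2$. So $(\zeta-1)^3=(\zeta^2-1)^3=-(\zeta-1)^3$, a contradiction.

If $p=2$, take $(c_1,c_2,c_3)=(1,a\zeta,(a+1)\zeta^2)$ with $a\in k$
general. Then $\delta=a(a+1)$ and $t=a+\zeta+1/(s^3+1)$, and $J$ is smooth
over the two branch values. The trace of $P$ lies in $J(K)$ and has
position 0, so it vanishes. Thus $P$ defines a torsor and a curve $E$ as
before. At $s=0,\infty$ the point $P$ has order 3, so there are two triple
fibres. The sections $U_i$ are disjoint, so $E$ is smooth. Its positions
are $0,0,4$, which become $6,6,2$ on reversing the numbering. Now apply
Lemma \ref{pattern}.
\end{proof}

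\section{Construction of the fake projective planes}

Let $p\ne7$ and let $(X,E)$ be an admissible pair. Let $\nu\colon X\to X'$
contract the three chains to points of type $\frac17(1,3)$, and let $X^0$
be the smooth part of $X'$. Put
$$D_i=\tfrac17\tau^i(\Theta_1+2\Theta_2+3E),\qquad
H=\nu^*K_{X'}=K_X+D_0+D_1+D_2 .$$
Then $H^2=H\cdot K_X=9/7$, and $K_{X'}$ is ample, as $X'$ has Picard
number 1.

If $L\in\Pic(X)$ is a nonzero torsion class, Riemann--Roch shows that
$K_X-L$ is effective. It must be a reduced fibre of multiplicity $n$. So
the torsion of $\Pic(X)$ is killed by $n$, and is trivial if $n=6$.

We now repeat the lattice argument of \cite{K1}. Let $\calR$ be the lattice
spanned by the nine curves, and $\overline\calR$ its primitive closure in
$\Pic(X)/\mathrm{torsion}$. The latter lattice has rank $10=b_2(X)$, so it
is unimodular at 7. Hence the discriminant group of $\overline\calR$ is
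cyclic. That of $\calR$ is $(\bbZ/7\bbZ)^3$, generated by the $D_i$. So
$\overline\calR/\calR$ has order 7. A generator $\sum j_iD_i$ is an
eigenvector of $\tau$ and has integral intersection with $K_X$. Thus
\begin{equation}\label{glue}
(j_0,j_1,j_2)\ \text{ is proportional to }\ (1,2,4)\ \text{ or }\ (1,4,2).
\end{equation}
The 7-primary torsion of $\Pic(X^0)=\Pic(X)/\calR$ is therefore
$\bbZ/7\bbZ$. It defines a cyclic cover $Z\to X'$ of degree 7, branched
exactly at the three singular points, and $Z$ is smooth.

\begin{theorem}\label{main}
The surface $Z$ is a fake projective plane with $K_Z^2=9$, on which $G$
acts faithfully. If $n\ne3$, then $p_g(Z)=0$. Nonisomorphic admissible
pairs give nonisomorphic surfaces.
\end{theorem}

Since $K_Z$ is the pull-back of $K_{X'}$, it is ample and $K_Z^2=9$. The
cover is unique, so $\tau$ lifts to $Z$. By \eqref{glue} the resulting
group of order 21 is nonabelian.

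\begin{lemma}\label{betti} $b_1(Z)=0$ and $b_2(Z)=1$.
\end{lemma}

\begin{proof}
By Kummer theory the maximal pro-7 quotient of $\pi_1(X^0)$ has
abelianization $\bbZ/7\bbZ$. So it is cyclic of order 7. Hence the normal
subgroup $\pi_1(Z)$ of index 7 has no nontrivial pro-7 quotient, and
$b_1(Z)=0$. The Euler number of $Z$ is $7(12-12)+3=3$.
\end{proof}

\begin{lemma}\label{pg} If $n\ne3$, then $p_g(Z)=0$.
\end{lemma}

\begin{proof}
Otherwise an eigenvector in $H^0(K_Z)$ gives an effective divisor on $X'$
whose class differs from $K_{X'}$ by 7-torsion. Its strict transform
$\Gamma$ is numerically $H-D$, where $D$ is an effective $\bbQ$-divisor on
the chains. Here $D\equiv\sum(1+j_i)D_i$ modulo $\calR$, with $(j_i)$ zero
or as in \eqref{glue}. The least nonnegative residues of the $3+3j_i$
modulo 7 are $3,3,3$, or $4,5,0$, or $6,1,2$. So the coefficients in $D$ of
the three $(-3)$-curves add up to at least $9/7$. Hence
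$\Gamma\cdot K_X\le0$, and $\Gamma$ is vertical.

Now $H\cdot\Gamma=9/7$, while $H\cdot\Theta_{3i}=3n/7>9/7$. It follows that
$n=4$ and $\Gamma$ is the reduced fibre of multiplicity 4. Then $\Gamma$ is
numerically equivalent to $K_X$, so $(j_i)=0$ and $\Gamma\sim K_X$. This
contradicts $p_g(X)=0$.
\end{proof}

\begin{lemma}\label{iso} The surface $Z$ determines the pair $(X,E)$.
\end{lemma}

\begin{proof}
It suffices to show that the covering group is a Sylow subgroup of the
finite group $\Aut(Z)$. If not, it lies in a group of order 49, and $X$ has
an automorphism of order 7. This preserves the fibre over $\infty$ and both
multiple fibres, so it acts on the generic fibre. But the generic fibre has
at most $2|J(K)|=6$ automorphisms.
\end{proof}

Theorem \ref{main} follows from Lemmas \ref{betti}, \ref{pg} and \ref{iso}.

\section{Classification}

\begin{theorem}\label{six}
Let $p\ne2,3,7$. Up to isomorphism there are exactly six fake projective
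planes over $k$ with $p_g=0$ that admit a faithful action of $G$. They are
the covers of the pairs in Propositions \ref{23} and \ref{24}.
\end{theorem}

Let $Z$ be such a surface. Since $b_1=p_g=0$, we have $H^1(\calO_Z)=0$ and
$K_Z^2=9$. Let $X$ be the minimal resolution of the quotient $X'$ of $Z$ by
the subgroup of order 7, and $\tau$ the induced automorphism of order 3. We
follow the outline of \cite{K2}, avoiding uniformization and machine
computation.

\begin{lemma}\label{fix}
The surface $X'$ has three singular points, of type $\frac17(1,3)$,
permuted cyclically by $\tau$. The fixed points of $\tau$ on $X$ are
isolated, of type $\frac13(1,2)$.
\end{lemma}

\begin{proof}
The group $G$ has no faithful representation of dimension 2, so it fixes no
point. Any two curves on $Z$ meet. Hence an element of order 3 fixes no
curve, since that curve would meet a conjugate curve. A curve fixed by the
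subgroup of order 7 would be unique, hence $G$-invariant. The character on
its normal bundle would be invariant under conjugation, hence trivial,
which is impossible. By the Lefschetz formula every nontrivial element has
three fixed points. Those of the subgroup of order 7 form one $G$-orbit.

For a quotient singularity let $\epsilon$ be the number of exceptional
curves plus the square of the discrepancy divisor. For the quotient of $Z$
by a subgroup of prime order $l$, Noether's formula on the resolution gives
$\sum\epsilon=9-9/l$. The types $\frac17(1,1)$, $\frac17(1,2)$,
$\frac17(1,3)$, $\frac17(1,6)$ have $\epsilon=-18/7$, $6/7$, $18/7$, $6$.
The types $\frac13(1,1)$, $\frac13(1,2)$ have $\epsilon=2/3$, $2$. The
lemma follows.
\end{proof}

\begin{lemma}\label{ell}
The surface $X$ is a minimal elliptic surface with multiplicities $(2,3)$,
$(2,4)$ or $(3,3)$, and $\tau$ is a translation.
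\end{lemma}

\begin{proof}
We have $p_g(X)=q(X)=0$ and $K_X^2=0$. The pull-back $H$ of $K_{X'}$ is
nef, with $H^2=H\cdot K_X=9/7$. So $-K_X$ is not effective, and $2K_X$ is
effective by Riemann--Roch. Every curve $\Gamma$ on $Z$ has
$(K_Z\cdot\Gamma)^2=9\Gamma^2$. Hence $H$ has degree at least $3/7$ on any
$(-1)$-curve. If $X$ were not minimal, the pull-back $K_0$ of the canonical
class of its minimal model would have $K_0^2\ge1$ and
$0\le H\cdot K_0\le6/7$. This contradicts the Hodge index theorem.

So $X$ is minimal and properly elliptic. It has no wild fibres, as
$H^1(\calO_X)=0$. Let $E$ be one of the three $(-3)$-curves, and
$n=E\cdot F$. The multiplicities $m_1,\dots,m_r$ divide $n$, and
$E\cdot K_X=1$ gives $r-1-\sum1/m_i=1/n$. The solutions are the three
stated ones, and $(2,2,2)$ with $n=2$. The last violates the Hurwitz
formula for $E\to\bbP^1$.

The minimal resolution of $X/\langle\tau\rangle$ is crepant and contains a
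$(-3)$-curve, so the preceding paragraph applies to it too. If $\tau$ acted
nontrivially on the base, that curve would have fibre degree $3n>6$. Thus
$\tau$ acts on the generic fibre. It has no fixed point there, so it is a
translation.
\end{proof}

\begin{lemma}\label{adm} The pair $(X,E)$ is admissible.
\end{lemma}

\begin{proof}
The three $A_2$ chains are vertical and are permuted by $\tau$, so they lie
in one fibre. This fibre has at most nine components. Hence it is of type
$mI_9$ or $IV^*$. In the second case the chains are the three arms, and
$n\equiv1$ or $2$ modulo 3. Then $n=4$ and $E$ meets the central component.
The map $E\to\bbP^1$ would have total ramification at least $3+2+2>6$,
which is impossible.

So the Jacobian is a rational elliptic surface with a fibre of type $I_9$
and a section of order 3. It has an equation $y^2+a_1xy+a_3y=x^3$, with
forms $a_i$ of degree $i$ and discriminant $a_3^3(a_1^3-27a_3)$. Thus $a_3$
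has a triple zero at which $a_1\ne0$, and the Jacobian is $J$.

It remains to show that $m=1$. The components of the fibre correspond to
the positions in $\frac1m\bbZ/\frac9m\bbZ$, and $\tau$ shifts positions by
$\pm3$. Since $\tau$ moves the components, $m\ne3$. By Lemmas \ref{pattern}
and \ref{double}, only the case $m=2$, $n=6$ has to be excluded. There
$H\cdot\Theta_3=9/7$, so the image of $\Theta_3$ in $X'$ is numerically
equivalent to $K_{X'}$. The computation of the torsion of $\Pic(X^0)$ in
Section 5 did not use $m=1$. It shows that this torsion has order 7 and is
killed by pull-back to $Z$. So $K_Z$ is effective, a contradiction.
\end{proof}

Now Theorem \ref{six} follows from Lemma \ref{adm}, Theorem \ref{main} and
Propositions \ref{23}, \ref{24} and \ref{33}. Over $\bbC$, the
identifications in \cite{Bo} show that Case II gives the surface of
\cite{K1} and its conjugate, and Case I the pair in the class $C20$.
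Proposition \ref{24} gives the pair of \cite{BK}.

\section{The remaining characteristics}

\begin{theorem}\label{all}
Over every algebraically closed field there is a fake projective plane with
$K^2=9$ and an automorphism of order $7$.
\end{theorem}

For $p\ne7$ this follows from Theorem \ref{main} and Propositions \ref{24}
and \ref{33}. For $p=7$ we reduce a complex surface.

Let $D$ be a cubic division algebra over $\bbQ(\sqrt{-7})$ ramified exactly
at the two primes over 2. Fix an involution of the second kind whose
unitary group has signature $(2,1)$. Let $D_2$ be the completion at one of
these primes, and $\mathfrak m$ the maximal ideal of its maximal order. Let
$\Lambda\subset SU(\bbQ)$ be a principal arithmetic subgroup whose level is
hyperspecial away from 2 and 7, is $SL_1(D_2)$ at 2, and is a maximal
parahoric subgroup $P_7$ at 7. By \cite{PY} 5.9 (see also \cite{Dz}), the
subgroup $\Lambda^+=\Lambda\cap(1+\mathfrak m)$ has index 7 and
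uniformizes a complex fake projective plane $Z$, for either type of $P_7$.
We take for $P_7$ the stabilizer of an almost $\pi$-modular lattice, where
$\pi=\sqrt{-7}$.

\begin{lemma}\label{good}
The surface $Z$ has a smooth projective model over a discrete valuation
ring of residue characteristic $7$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the corresponding compact open subgroup of the finite
adelic group of unitary similitudes, with factor
$\bbZ_2^*\times(1+\mathfrak m)\subset\bbQ_2^*\times D_2^*$ at 2. Its
rational elements have multiplier 1 and reduced norm $\pm1$, so they form
the group $\pm\Lambda^+$. Thus $Z$ is a component of the Shimura variety of
level $\mathcal K$.

Shrink $\mathcal K$ away from 7 to a sufficiently small normal subgroup
$\mathcal K'$. By \cite{RZ} Ch.~6 there is a quasi-projective moduli scheme
over $\bbZ_7[\pi]$ of chains of polarized abelian varieties of dimension 9,
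with $D$-action and level $\mathcal K'$. Its generic fibre contains the
Shimura variety as a union of components. The flat closure $\mathcal M$ of
the generic fibre is \'etale locally isomorphic to the local model. For odd
rank, signature $(r,1)$ and almost $\pi$-modular level, the local model is
smooth by a theorem of Richarz (\cite{Ar} Proposition 4.16). So
$\mathcal M$ is smooth.

It is also proper, by the argument of \cite{Ko} \S5. Indeed, the rational
character group of the toric part of a semistable reduction is a $D$-module
of dimension at most $9<18$ over $\bbQ$, hence zero.

The automorphism group of a geometric point with level $\mathcal K$ is
finite, has multiplier 1, and embeds in the pro-2 group $1+\mathfrak m$.
The algebra $D_2$ has no quadratic subfield, so this group is $\{\pm1\}$.
Therefore $\mathcal K/{\pm}\mathcal K'$ acts freely on $\mathcal M$. After
a finite extension of the base, a component of the quotient is the required
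model.
\end{proof}

The geometric special fibre $Z_0$ of this model has $b_1=0$, $b_2=1$ and
$K^2=9$. Its canonical class has positive degree, so it is ample. Hence the
action of $\Lambda/\Lambda^+$ extends to the model, after a further
extension of the base.

By strong approximation $\Lambda$ is dense in $SL_1(D_2)$. So $\Lambda^+$
maps onto $(1+\mathfrak m)/(1+\mathfrak m^2)\cong\bbF_8$, on which
$\Lambda/\Lambda^+\cong\bbF_8^*$ acts nontrivially. Thus this group of
order 7 acts nontrivially on $H^1(Z,\bbZ/2\bbZ)=H^1(Z_0,\bbZ/2\bbZ)$, and
therefore on $Z_0$. This completes the proof of Theorem \ref{all}.

\end{document}
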